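# The Payne–Pólya–Weinberger conjecture for all consecutive eigenvalues in dimensions three, four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\in\{3,4,5\}$. We prove that the ratio of any two consecutive Dirichlet eigenvalues of a bounded open set in $\mathbb R^n$ is at most the ratio of the first two eigenvalues of a ball, and we determine all cases of equality. The test functions are obtained by gluing copies of Weinberger's vector field through Clifford multiplication. A degree argument makes them orthogonal to any prescribed number of eigenfunctions.

## 1. Introduction

Let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ be the Dirichlet eigenvalues of a nonempty bounded open set $\Omega\subset\mathbb R^n$. Let $j_{\nu,k}$ be the $k$-th positive zero of the Bessel function $J_\nu$, and put
$$\nu=\tfrac n2-1,\qquad a=j_{\nu,1}^2,\qquad b=j_{\nu+1,1}^2 .$$
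These are the first two eigenvalues of the unit ball $\mathbb B$. The Payne–Pólya–Weinberger conjecture [10], in its $n$-dimensional form, states that
$$\frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}\le\frac ba\qquad\text{for every }m\ge1. \tag{1}$$

**Previously known results.**

- The argument of Payne, Pólya and Weinberger [10], extended to $\mathbb R^n$ by Thompson [13], gives the bound $1+4/n$.
- Ashbaugh and Benguria proved (1) in all dimensions for $m=1$ [2] and for $m=2,3$ [3].
- Song and Zhang [12] and, independently, Shi [11] proved (1) in all dimensions for $m=4$.
- Huang, Song, Zhou and Zou [6] proved (1) for every $m$ when $n=2$, and left $n\ge3$ open.

To our knowledge, for $n\ge3$ and $m\ge5$ the best known constant was still $1+4/n$.

**Theorem 1.** *Let $n\in\{3,4,5\}$. Then (1) holds for every nonempty bounded open set $\Omega\subset\mathbb R^n$ and every $m\ge1$.*

*Equality holds if and only if $\Omega$ is a disjoint union of open sets $\Omega_1,\dots,\Omega_m,\Omega'$ such that $H^1_0(\Omega_j)=H^1_0(B_j)$ for balls $B_j$ of a common radius, and either $\Omega'=\emptyset$ or $\lambda_1(\Omega')\ge\lambda_2(B_1)$. In particular, the inequality is strict when $\Omega$ is connected and $m\ge2$.*

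Thus the constants $7/3$, $2$, $9/5$ are replaced by the sharp constants $2.045\ldots$, $1.796\ldots$, $1.645\ldots$. We do not settle the case $n\ge6$. Our topological step works in every dimension, but our energy estimate uses $3\le n\le5$.

**Method and credit.** Our construction resembles the scheme that Bucur and Henrot [4] used for the second Neumann eigenvalue. They glue two isometric copies of Weinberger's field [15], with the indicator functions of two half-spaces as weights. A topological degree argument then makes all components orthogonal to two eigenfunctions at once.

We glue $m$ copies of the field, with the first $m$ eigenfunctions as weights and with isometries given by Clifford multiplication. The degree is that of the Bott element. The same obstruction underlies the Clifford spectrum of a tuple of matrices [7, 9]. For $n=2$ the construction reduces to the winding number argument of [6].

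Two further ideas are borrowed. The scalar energy identity (Lemma 4) is due to Song and Zhang [12], extending Li, Tang and Zhang [8]. The device of singling out one real component, and counting the energy of the others with extra weight, comes from [6]. The main new estimate is Proposition 8, which controls the spin–orbit term created by Clifford multiplication without losing the sharp constant.

**Notation.** Fix Hermitian matrices $\gamma_1,\dots,\gamma_n$ on a finite-dimensional complex inner product space $S$, satisfying $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}I$. Put $\gamma(x)=\sum x_i\gamma_i$, so that $|\gamma(x)c|=|x||c|$ for $c\in S$.

We write $\langle\cdot,\cdot\rangle$ for the real part of the inner product of $S$. Components and orthogonal complements in $S$ refer to this real inner product. For scalar or $S$-valued $u\in H^1(\mathbb R^n)$, set
$$q_\lambda(u)=\int_{\mathbb R^n}\big(|\nabla u|^2-\lambda|u|^2\big)\,dx .$$
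Functions in $H^1_0(\Omega)$ are extended by zero.

## 2. Simultaneous orthogonality

**Proposition 2.** *Let $n\ge2$, and let $G:\mathbb R^n\to\mathbb R^n$ be continuous, with $G(x)=x/|x|$ for $|x|\ge1$. Let $\psi_1,\dots,\psi_m$ be real orthonormal functions in $L^2(\Omega)$. Then there are $y\in\mathbb R^n$ and $c_1,\dots,c_m\in S$, not all zero, such that $u=\sum_k\psi_kc_k$ satisfies*
$$\int_\Omega \psi_j(x)\,\gamma(G(x-y))\,u(x)\,dx=0,\qquad j=1,\dots,m.$$

*Proof.* Let $T_i(y)$ be the real symmetric matrix with entries $\int_\Omega G_i(x-y)\psi_j\psi_k\,dx$. We must show that the Hermitian matrix
$$T(y)=\sum_iT_i(y)\otimes\gamma_i$$
is singular for some $y$. Suppose that it is always invertible.

Since $\Omega$ is bounded, $T(y)+I\otimes\gamma(y/|y|)\to0$ as $|y|\to\infty$. Approximate the $T_i$ by smooth symmetric matrix functions, and interpolate linearly in a distant annulus. We may thus assume that $T$ is smooth and invertible on a ball $\{|y|\le\rho\}$, is still of the form $\sum T_i\otimes\gamma_i$, and equals $-I\otimes\gamma(y/\rho)$ on the boundary.

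Put $U=T(T^2)^{-1/2}$ and $Z=I\otimes\gamma_1\cdots\gamma_n$. Then
$$U^2=I,\qquad U\,dU=-dU\,U,\qquad UZU=(-1)^{n-1}Z .$$
Consequently
$$\operatorname{tr}\big(Z(dU)^n\big)=(-1)^n\operatorname{tr}\big(ZU(dU)^nU\big)=-\operatorname{tr}\big(Z(dU)^n\big),$$
so this $n$-form vanishes. By Stokes' theorem,
$$\int_{|y|=\rho}\operatorname{tr}\big(ZU(dU)^{n-1}\big)=0 .$$

On this sphere, $U$ agrees with the linear map $U_0(y)=-I\otimes\gamma(y/\rho)$. Stokes' theorem applied to $U_0$ shows that the same integral equals
$$\int_{|y|\le\rho}\operatorname{tr}\big(Z(dU_0)^n\big)=(-1)^n\,n!\,|\mathbb B|\operatorname{tr}(Z^2).$$
This is nonzero because $Z^2=\pm I$, a contradiction. ∎

## 3. The radial profile

From now on $n\in\{3,4,5\}$. Define
$$\alpha_0=\frac an-2,\qquad \beta=2b-3a-\frac12,$$
$$\kappa_0=\frac b{n+2}-\frac an,\qquad \kappa_1=\frac{b^2}{(n+2)^2(n+4)}-\frac{a^2}{n^2(n+2)} .$$
The only numerical input is the following four Bessel zeros [1]:
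$$j_{1/2,1}=\pi,\quad j_{1,1}=3.83170\ldots,\quad j_{3/2,1}=4.49340\ldots,$$
$$j_{2,1}=5.13562\ldots,\quad j_{5/2,1}=5.76345\ldots,$$
the first being exact. They give the table below, in which decimals are truncated. The last column defines an auxiliary constant $\mu$.

| $n$ | $a$ | $b$ | $\alpha_0$ | $\beta$ | $\kappa_0$ | $\kappa_0+\kappa_1$ | $\mu$ |
|---|---|---|---|---|---|---|---|
| 3 | 9.869 | 20.190 | 1.289 | 10.27 | 0.748 | 0.913 | $1$ |
| 4 | 14.681 | 26.374 | 1.670 | 8.20 | 0.725 | 0.895 | $3/5$ |
| 5 | 20.190 | 33.217 | 2.038 | 5.36 | 0.707 | 0.879 | $1/4$ |

In each of the three cases,
$$b-a-\tfrac14>n+7,\qquad \kappa_0<\tfrac34,\qquad \kappa_0+\kappa_1<\tfrac{11}{12}, \tag{2}$$
$$\alpha_0\ge\tfrac{n-1}2,\qquad \alpha_0+\mu\ge\tfrac94,\qquad \tfrac a2-2(n-3)+\tfrac12\big(\mu(n-4)+\mu^2\big)<6.3 . \tag{3}$$

Throughout, $r=|x|$, $\omega=x/r$, $s=r^2$ and $t=1-s$. A prime denotes $d/dr$. Let
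$$\phi(r)=r^{-\nu}J_\nu(\sqrt a\,r)$$
be the first eigenfunction of $\mathbb B$. Following [2], put
$$g(r)=C\,\frac{J_{\nu+1}(\sqrt b\,r)}{J_\nu(\sqrt a\,r)}\quad(r<1),\qquad g(r)=1\quad(r\ge1),$$
where $C$ makes $g$ continuous. Set $G(x)=g(r)\omega$ and $p=1-g^2$. Bessel's equation gives
$$g''+\Big(\frac{n-1}r+2\frac{\phi'}\phi\Big)g'+\Big(b-a-\frac{n-1}s\Big)g=0\qquad(0<r<1). \tag{4}$$

We shall compare $g^2/s$ and $p$ with the polynomials
$$M=1+t+\frac{t^2}3+\frac{t^3}{24},\qquad P=1-sM=\frac{16t^2+7t^3+t^4}{24}.$$

**Lemma 3.** *On $[0,1]$, the quotient $g/r$ is a smooth positive function of $s$, and $g'(1)=0$. For $0<r<1$,*
$$-\frac{\phi'}{r\phi}\ge\frac2t+\alpha_0,\qquad 1\le\frac{g^2}s\le M,\qquad p\ge P. \tag{5}$$

*Proof.* Put $z_k=j_{\nu,k}^2/a$ and $w_k=j_{\nu+1,k}^2/b$, so that $z_1=w_1=1$. The functions $\sqrt r\,J_\nu(\sqrt a\,r)$ and $\sqrt r\,J_{\nu+1}(\sqrt b\,r)$ solve equations of the form $F''+VF=0$. The second coefficient $V$ exceeds the first by $b-a-(n-1)/s$, which is positive for $r\ge1$. Sturm's comparison theorem gives $1<w_k<z_k$ for $k\ge2$.

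We use the product formula for $J_\nu$ and Rayleigh's sums [14, Ch. XV]:
$$\sum_kj_{\nu,k}^{-2}=\frac1{4(\nu+1)},\qquad \sum_kj_{\nu,k}^{-4}=\frac1{16(\nu+1)^2(\nu+2)} .$$
The product formula gives
$$-\frac{\phi'}{r\phi}=\frac2t+\sum_{k\ge2}\frac2{z_k-s},\qquad \frac gr=\text{const}\cdot\prod_{k\ge2}\frac{1-s/w_k}{1-s/z_k}.$$
The sum is increasing in $s$ and equals $\alpha_0$ at $s=0$. This proves the first inequality in (5). The product is smooth and positive on $[0,1]$. Since $\phi'/\phi$ has a pole at $r=1$, equation (4) forces $g'(1)=0$.

Next, write
$$\kappa(s):=-\frac d{ds}\log\frac{g^2}s=\sum_{j\ge0}\kappa_js^j,\qquad \kappa_j=2\sum_{k\ge2}\big(w_k^{-j-1}-z_k^{-j-1}\big)>0 .$$
By Rayleigh's sums, $\kappa_0$ and $\kappa_1$ are the numbers defined above. Also $\sum_j\kappa_j=\kappa(1)=1$, because $g'(1)=0$. Hence, by (2),
$$0<\kappa(s)\le s^2+\kappa_0(1-s)+(\kappa_0+\kappa_1)s(1-s)\le1-\frac t3+\frac{t^2}{12}.$$
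On the other hand,
$$\frac{dM}{dt}-\Big(1-\frac t3+\frac{t^2}{12}\Big)M=\frac{t^2(12-4t-4t^2-t^3)}{288}\ge0 .$$
Thus $0\le\frac d{dt}\log(g^2/s)\le\frac d{dt}\log M$. Integrating from $t=0$ gives $1\le g^2/s\le M$, and therefore $p\ge P$. ∎

In particular, $G$ is bounded and Lipschitz, $0<g\le1$ for $r>0$, and $p=O(t^2)$ as $r\to1$.

**Lemma 4** ([12, Proposition 3.2]). *For real $f\in H^1(\mathbb R^n)$,*
$$q_a(f)-\sum_iq_b(G_if)=\int_{\mathbb B}p\,\Big|\nabla f-f\frac{\nabla\phi}\phi\Big|^2dx+\int_{|x|>1}\Big(b-a-\frac{n-1}s\Big)f^2dx .$$

*Proof.* We have
$$\sum_i|\nabla(G_if)|^2=g^2|\nabla f|^2+gg'\,\partial_r(f^2)+\Big(g'^2+\frac{(n-1)g^2}s\Big)f^2 .$$
Outside $\mathbb B$, the integrands on the two sides of the identity agree. Inside $\mathbb B$, by (4) and $\Delta\phi=-a\phi$, their difference is
$$\operatorname{div}\big[(p\phi'/\phi-gg')f^2\omega\big].$$
The field $(p\phi'/\phi-gg')\omega$ is smooth on $\overline{\mathbb B}$ and vanishes on $\partial\mathbb B$. So the difference integrates to zero. ∎

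## 4. Radial inequalities

In this section, $f$ and $h$ are real smooth functions with compact support in $[0,\infty)$. We write
$$d\sigma=r^{n-1}dr,\qquad f^\sharp=f'-\frac{\phi'}\phi f,\qquad \Lambda=\frac18+\frac{2s}3-6s^2-s^3 .$$

**Lemma 5.** *If $f(0)=0$, then*
$$\int_0^1\Big[f'^2+\Big(\frac{n-1}s-a\Big)f^2\Big]d\sigma\ge\int_0^1\Lambda f^2d\sigma-\frac{n+1}2f(1)^2, \tag{6}$$
$$\int_0^1P\Big[(f^\sharp)^2+\frac{n-1}sf^2\Big]d\sigma\ge\int_0^1\Big(2M-\frac\Lambda2\Big)f^2d\sigma . \tag{7}$$

*Proof.* Let $k=r\big(\frac{n+1}2+s\big)-\frac1r$, so that $k(1)=\frac{n+1}2$. Put
$$\Lambda_n=k'+\frac{n-1}rk-k^2+\frac{n-1}s-a .$$
Explicitly,
$$\Lambda_3=10-a+3s-4s^2-s^3,$$
$$\Lambda_4=15-a+\tfrac74s-5s^2-s^3,$$
$$\Lambda_5=21-a-6s^2-s^3 .$$
The table shows that $\Lambda_n\ge\Lambda$ on $[0,1]$.

For a smooth weight $w\ge0$, expand $\int_0^1w(f'+kf)^2d\sigma\ge0$ and integrate by parts. This gives
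$$\int_0^1w\Big[f'^2+\Big(\frac{n-1}s-a\Big)f^2\Big]d\sigma\ge\int_0^1(w\Lambda+w'k)f^2d\sigma-\frac{n+1}2w(1)f(1)^2. \tag{8}$$
The choice $w=1$ proves (6).

For (7), put $Q=dP/dt=t(32+21t+4t^2)/24$, so that $P'=-2rQ$. Since $P\phi'/\phi$ vanishes at $r=1$, integration by parts gives
$$\int_0^1P(f^\sharp)^2d\sigma=\int_0^1\Big[P(f'^2-af^2)+P'\frac{\phi'}\phi f^2\Big]d\sigma .$$
By (5) and $\alpha_0\ge\frac{n-1}2$,
$$P'\Big(k+\frac{\phi'}\phi\Big)\ge2Q(1-s-s^2)+\frac{4sQ}t .$$
In view of (8) with $w=P$, it remains to show that
$$\Pi:=\Big(P+\frac12\Big)\Lambda+2Q(1-s-s^2)+\frac{4sQ}t-2M\ge0\qquad(0\le t\le1).$$
Substituting $s=1-t$ gives
$$576\,\Pi=132+384t-3392t^2+5613t^3-1629t^4-976t^5-48t^6+24t^7 .$$
Equivalently,
$$9216\,\Pi=109+1214t+(1-2t)^2\big(2003+12942t-10516t^2-4024t^3-96t^4+96t^5\big).$$
The last bracket is at least $2003-1694t>0$. ∎

**Lemma 6.** *We have*
$$\int_1^\infty\Big[f'^2+\Big(\beta-\frac{n+3}s\Big)f^2\Big]d\sigma\ge\frac{n+1}2f(1)^2, \tag{9}$$
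$$\int_1^\infty\big[f'^2+\beta f^2\big]d\sigma\ge\frac{n+3}2f(1)^2. \tag{10}$$

*Proof.* Put $F=r^{(n-1)/2}f$ and $c=(n-1)(n-3)/4\ge0$. Then
$$\int_1^\infty f'^2d\sigma=\frac{n-1}2F(1)^2+\int_1^\infty\Big(F'^2+\frac csF^2\Big)dr .$$
For any smooth $w$, expanding $\int_1^\infty(F'+wF)^2dr\ge0$ gives
$$\int_1^\infty\big[F'^2+(w^2-w')F^2\big]dr\ge w(1)F(1)^2 .$$
Since $\beta>4$, the choice $w=2$ proves (10).

For (9), take $w=2-r^{-2}$, so that $w(1)=1$. For $r\ge1$,
$$w^2-w'=4-\frac5s+\frac1{r^2}\Big(1-\frac1r\Big)^2\le\frac{81}{16}-\frac6s\le\beta-\frac{n+3-c}s .$$
The last step follows from the table, because $n+3-c$ equals $6$, $\frac{25}4$, $6$ for $n=3,4,5$. ∎

For an integer $\ell\ge0$, put $L=\ell(\ell+n-2)$ and define
$$R_\ell(f)=\int_0^1p\Big[(f^\sharp)^2+\frac Lsf^2\Big]d\sigma+\int_1^\infty\Big(b-a-\frac14-\frac{n-1}s\Big)f^2d\sigma,$$
$$K_\ell(f)=R_\ell(f)+\frac12\int_0^\infty\Big[f'^2+\Big(\frac Ls-a\Big)f^2\Big]d\sigma,$$
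$$W(f,h)=\int_0^\infty\frac{g^2}sfh\,d\sigma .$$
By (2), $R_\ell\ge0$. The superscripts "in" and "out" denote the contributions of $(0,1)$ and $(1,\infty)$. Note that
$$K_\ell^{\rm out}(f)=\frac12\int_1^\infty\Big[f'^2+\Big(\beta+\frac{L-2n+2}s\Big)f^2\Big]d\sigma . \tag{11}$$

**Proposition 7.**

*(a) If $f(1)=0$, then $K_0(f)\ge0$.*

*(b) If $\ell\ge1$ and $f(0)=0$, then $K_\ell(f)\ge2\ell\,W(f,f)$.*

*(c) If $\ell\ge1$ and $f(0)=h(0)=0$, then*
$$R_\ell(f)+K_\ell(h)+2(n-2)W(h,h)-4\sqrt L\,W(f,h)\ge0 . \tag{12}$$

*Proof of (a).* We have $K_0^{\rm in}(f)\ge0$ because $a=\lambda_1(\mathbb B)$. We have $K_0^{\rm out}(f)\ge0$ by (9) and (11), because $2n-2\le n+3$.

*Proof of (b).* First let $\ell=1$, so that $L=n-1$. By (5), (6) and (7),
$$K_1^{\rm in}(f)\ge\int_0^12Mf^2d\sigma-\frac{n+1}4f(1)^2\ge2W^{\rm in}(f,f)-\frac{n+1}4f(1)^2 .$$
By (9) and (11),
$$K_1^{\rm out}(f)\ge2W^{\rm out}(f,f)+\frac{n+1}4f(1)^2 .$$
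Adding these proves the case $\ell=1$.

For $\ell\ge2$ we have $L-(n-1)=(\ell-1)(\ell+n-1)\ge4(\ell-1)$. Since $g\le1$, it follows that $K_\ell(f)-K_1(f)\ge2(\ell-1)W(f,f)$.

*Proof of (c).* We treat the exterior, the interior coupling term and the remaining interior terms in turn.

*Step 1: the exterior.* We have $4\sqrt L\,fh\le8f^2+\frac L2h^2$. By (2), $R_\ell^{\rm out}(f)\ge\int_1^\infty8s^{-1}f^2d\sigma$. So, by (11) and (10), the exterior part of (12) is at least
$$\frac12\int_1^\infty\Big[h'^2+\Big(\beta+\frac{2n-6}s\Big)h^2\Big]d\sigma\ge\frac{n+3}4h(1)^2 . \tag{13}$$

*Step 2: the interior coupling term.* The weight $p$ vanishes at $r=1$, so we first rewrite $W^{\rm in}$ with a coefficient that also vanishes there. Let $\Phi=\phi\,e^{-\mu s/2}$, and define
$$\eta(r)=\frac1{\Phi(r)}\int_r^1\frac{g(\rho)^2}\rho\,\Phi(\rho)\,d\rho .$$
Then $\eta$ is smooth and nonnegative on $[0,1]$, $\eta(1)=0$, and
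$$\eta'+\Big(\frac{\phi'}\phi-\mu r\Big)\eta=-\frac{g^2}r . \tag{14}$$

We claim that $8\eta^2\le p$. Let $\bar\eta=t/4+t^2/10$. By (3) and (5),
$$-\frac{(\bar\eta\Phi)'}{r\Phi}\ge2\frac{d\bar\eta}{dt}+\Big(\frac2t+\frac94\Big)\bar\eta=1+\frac{93}{80}t+\frac9{40}t^2\ge M\ge\frac{g^2}s .$$
Multiplying by $r\Phi$ and integrating from $r$ to $1$ gives $\eta\le\bar\eta$. The claim follows from
$$P-8\bar\eta^2=t^2\Big(\frac16-\frac{13}{120}t-\frac{23}{600}t^2\Big)\ge0 .$$

Put $h^\flat=h'+\big(\frac{n-2}r+\mu r\big)h$. Integrating $(r^{n-2}\eta fh)'$ over $(0,1)$ and using (14), we obtain
$$W^{\rm in}(f,h)=\int_0^1\frac\eta r\big(f^\sharp h+fh^\flat\big)d\sigma .$$
Apply $4XY\le8X^2+\frac12Y^2$ to each of the two products, and use $8\eta^2\le p$. This gives
$$4\sqrt L\,W^{\rm in}(f,h)\le R_\ell^{\rm in}(f)+\frac12\int_0^1\Big[(h^\flat)^2+\frac Lsh^2\Big]d\sigma .$$
Integration by parts also gives
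$$\int_0^1(h^\flat)^2d\sigma=\int_0^1\big[h'^2+(\mu(n-4)+\mu^2s)h^2\big]d\sigma+(n-2+\mu)h(1)^2 .$$
Hence the interior part of (12) is at least
$$R_\ell^{\rm in}(h)+\int_0^1\Big[2(n-2)\frac{g^2}s-\frac{a+\mu(n-4)+\mu^2}2\Big]h^2d\sigma-\frac{n-2+\mu}2h(1)^2 . \tag{15}$$

*Step 3: the remaining terms.* Since $n\le5$ and $\mu\le1$, the boundary term in (15) is absorbed by (13).

We have $L\ge n-1$ and $(p-P)/s=M-g^2/s\ge0$. So (7) gives
$$R_\ell^{\rm in}(h)\ge\int_0^1\Big[2M-\frac\Lambda2+(n-1)\Big(M-\frac{g^2}s\Big)\Big]h^2d\sigma .$$
After inserting this in (15), the coefficient of $h^2$ is
$$(n+1)M+(n-3)\frac{g^2}s-\frac\Lambda2-\frac{a+\mu(n-4)+\mu^2}2 .$$
Since $M\ge2-s\ge1$ and $g^2/s\ge1$, the first two terms add up to at least $8-4s+2(n-3)$. By (3), the coefficient is therefore at least
$$8-4s-\frac\Lambda2-6.3\ \ge\ 1.6-\frac{13}3s+3s^2\ \ge\ 1.6-\frac{169}{108}\ >\ 0 .$$
This proves (12). ∎

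## 5. The energy of the test functions

**Proposition 8.** *Let $u\in H^1(\mathbb R^n;S)$. Let $\xi\in S$ be a unit vector such that $\int_{\partial\mathbb B}u$ is a real multiple of $\xi$, and put $v=u-\langle u,\xi\rangle\xi$. Then*
$$q_b\big(\gamma(G)u\big)+\frac14\int_{|x|>1}|u|^2dx\le q_a(u)+\frac12q_a(v). \tag{16}$$

*Proof.* For fixed $\xi$, both sides are continuous in $H^1$, and so is the constraint $\int_{\partial\mathbb B}v=0$. A smooth approximation can be corrected to satisfy the constraint by adding a fixed radial cutoff times a small vector. So we may assume that $u\in C_c^\infty$.

*Step 1: the spin–orbit operator.* On $S$-valued functions on the unit sphere, define
$$\Gamma=-\sum_{i<j}\gamma_i\gamma_j(x_i\partial_j-x_j\partial_i)=\sum_{k=1}^{n-1}\gamma(\tau_k)\gamma(\omega)\nabla_{\tau_k},$$
where $(\tau_k)$ is an orthonormal tangent frame. This operator is symmetric, annihilates constants, and commutes with the spherical Laplacian $\Delta_\omega$.

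Let $D=\sum\gamma_i\partial_i$. Then $\gamma(x)D=r\partial_r-\Gamma$ and $D\gamma(x)+\gamma(x)D=n+2r\partial_r$. It follows that
$$(\gamma(x)D)^2=(n-2+2r\partial_r)\gamma(x)D-r^2\Delta .$$
Applying this to functions homogeneous of degree zero gives the standard identity
$$\Gamma^2+(n-2)\Gamma=-\Delta_\omega . \tag{17}$$

The product rule gives
$$|\nabla_\omega(\gamma(\omega)u)|^2=|\nabla_\omega u|^2+(n-1)|u|^2+2\langle u,\Gamma u\rangle .$$
Therefore
$$q_b(\gamma(G)u)=\sum_iq_b(G_iu)+2\int_{\mathbb R^n}\frac{g^2}s\langle u,\Gamma u\rangle\,dx . \tag{18}$$

*Step 2: a basis adapted to $\xi$.* Let $\mathcal H_\ell$ be the space of real spherical harmonics of degree $\ell$. For $\ell\ge1$, let $Y$ run through an orthonormal basis of $\mathcal H_\ell$, and put $Y^*=L^{-1/2}\Gamma(Y\xi)$.

Each $\gamma_i\gamma_j$ with $i\ne j$ is skew, so $Y^*$ takes values in $\xi^\perp$. Together with (17), this shows that the functions $Y\xi$ and $Y^*$ form an orthonormal family, and that
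$$\Gamma(Y\xi)=\sqrt L\,Y^*,\qquad \Gamma Y^*=\sqrt L\,Y\xi-(n-2)Y^* . \tag{19}$$

The orthogonal complement of this family in $\mathcal H_\ell\otimes S$ is $\Gamma$-invariant and consists of $\xi^\perp$-valued functions. Choose an orthonormal basis of it made of eigenfunctions of $\Gamma$. By (17), their eigenvalues belong to $\{\ell,\,-(\ell+n-2)\}$.

For $\ell=0$, use normalized constant functions along $\xi$ and along an orthonormal basis of $\xi^\perp$.

*Step 3: reduction to Proposition 7.* Expand $u(r\omega)$ in this basis. The coefficients are real smooth functions of $r$, and they vanish at $r=0$ when $\ell\ge1$. The expansion of $v$ is obtained by deleting the terms parallel to $\xi$.

Apply Lemma 4 to each component of $u$, and use (18) and (19). The right side of (16) minus the left side is then a sum of terms of four kinds.

1. The constant along $\xi$, with coefficient $f$, contributes $R_0(f)\ge0$.
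2. A constant in $\xi^\perp$, with coefficient $f$, contributes $K_0(f)$. Here $f(1)=0$ by the choice of $\xi$, so this is nonnegative by Proposition 7(a).
3. An eigenfunction in the complement, with coefficient $f$, contributes at least $K_\ell(f)-2\ell\,W(f,f)$. This is nonnegative by Proposition 7(b).
4. A pair $Y\xi,Y^*$, with coefficients $f,h$, contributes the left side of (12). This is nonnegative by Proposition 7(c). ∎

## 6. Proof of Theorem 1

**The inequality.** Dilate $\Omega$ so that $\lambda_m(\Omega)=a$. Let $\psi_1,\dots,\psi_m$ be real orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_m$, and let $E$ be their real span. Then $q_a\le0$ on $E$.

Take $y$ and $u=\sum\psi_kc_k\ne0$ from Proposition 2, and translate so that $y=0$. Every component of $\gamma(G)u$ belongs to $H^1_0(\Omega)$ and is orthogonal to $E$. Also $|\gamma(G)u|=g|u|$. The variational principle gives
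$$(\lambda_{m+1}-b)\int g^2|u|^2dx\le q_b(\gamma(G)u).$$

Choose $\xi$ and $v$ as in Proposition 8. If $\int_{\partial\mathbb B}u=0$, any unit vector will do. Because $\xi$ is constant, every component of $u$ and of $v$ belongs to $E$. Thus $q_a(u)\le0$ and $q_a(v)\le0$. By (16),
$$(\lambda_{m+1}-b)\int g^2|u|^2dx+\frac14\int_{|x|>1}|u|^2dx\le0 . \tag{20}$$
Since $\int g^2|u|^2dx>0$, we obtain $\lambda_{m+1}\le b$. This is (1).

**The case of equality.** Suppose that $\lambda_{m+1}=b$. By (20), $u$ vanishes outside $\mathbb B$. A nonzero component of $u$ then lies in $H^1_0(\mathbb B)$ and has $q_a\le0$, so it is a multiple of $\phi\mathbf 1_{\mathbb B}$. Hence $\phi\mathbf 1_{\mathbb B}\in E$.

Elements of $E$ are smooth in $\Omega$, whereas $\phi'(1)\ne0$. So $\Omega\cap\partial\mathbb B=\emptyset$, and $\Omega$ is the disjoint union of the open sets $\Omega_1=\Omega\cap\mathbb B$ and $\widetilde\Omega=\Omega\setminus\overline{\mathbb B}$.

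We have $\phi\mathbf 1_{\mathbb B}\in H^1_0(\Omega_1)$. Multiplying this function by $\chi/\phi$, with $\chi\in C_c^\infty(\mathbb B)$, shows that $\chi\in H^1_0(\Omega_1)$. Therefore $H^1_0(\Omega_1)=H^1_0(\mathbb B)$.

It follows that $\widetilde\Omega$ has exactly $m-1$ eigenvalues below $b$, all of them at most $a$. If $m=1$, we are done. If $m\ge2$, inequality (1) for $\widetilde\Omega$ forces $\lambda_{m-1}(\widetilde\Omega)=a$ and $\lambda_m(\widetilde\Omega)=b$. Induction on $m$ gives the stated decomposition, with balls of radius one.

Conversely, every set of the stated form has $\lambda_m=\lambda_1(B_1)$ and $\lambda_{m+1}=\lambda_2(B_1)$. ∎

**Corollary 9.** *For $n\in\{3,4,5\}$, inequality (1) also holds for the Dirichlet eigenvalues of $-\Delta+V$ on $\Omega$, whenever $0\le V\in L^\infty(\Omega)$.*

*Proof.* Rescale and repeat the argument with the eigenfunctions of $-\Delta+V$. Since $g\le1$, inequality (16) gives
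$$q_b(\gamma(G)u)+\int Vg^2|u|^2dx\le\Big(q_a(u)+\int V|u|^2dx\Big)+\frac12\Big(q_a(v)+\int V|v|^2dx\Big)\le0 .$$
The variational principle again yields $\lambda_{m+1}\le b$. ∎

## References

1. M. Abramowitz and I. A. Stegun, *Handbook of Mathematical Functions*, National Bureau of Standards, 1964, Chapters 9–10.
2. M. S. Ashbaugh and R. D. Benguria, A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions, *Ann. of Math.* 135 (1992), 601–628.
3. M. S. Ashbaugh and R. D. Benguria, Isoperimetric bounds for higher eigenvalue ratios for the $n$-dimensional fixed membrane problem, *Proc. Roy. Soc. Edinburgh Sect. A* 123 (1993), 977–985.
4. D. Bucur and A. Henrot, Maximization of the second non-trivial Neumann eigenvalue, *Acta Math.* 222 (2019), 337–361.
5. A. Henrot, *Extremum Problems for Eigenvalues of Elliptic Operators*, Birkhäuser, 2006 (general background).
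6. L.-H. Huang, Z. Song, Y. Zhou and W. Zou, On the planar Payne–Pólya–Weinberger conjecture for ratios of consecutive Dirichlet eigenvalues, arXiv:2611.40467.
7. V. V. Kisil, Möbius transformations and monogenic functional calculus, *Electron. Res. Announc. Amer. Math. Soc.* 2 (1996), 26–33.
8. Y. Li, Q. Tang and H. Zhang, The Ashbaugh–Benguria reciprocal-gap conjecture for Dirichlet eigenvalues, arXiv:2607.01135.
9. T. A. Loring, K-theory and pseudospectra for topological insulators, *Ann. Physics* 356 (2015), 383–416.
10. L. E. Payne, G. Pólya and H. F. Weinberger, On the ratio of consecutive eigenvalues, *J. Math. and Phys.* 35 (1956), 289–298.
11. J. Shi, A sharp bound for the fourth consecutive Dirichlet eigenvalue ratio, arXiv:2612.08066.
12. Z. Song and R. Zhang, A sharp isoperimetric bound for the ratio of the fifth and fourth eigenvalues of Dirichlet Laplacian, arXiv:2610.31088.
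13. C. J. Thompson, On the ratio of consecutive eigenvalues in $N$-dimensions, *Stud. Appl. Math.* 48 (1969), 281–283.
14. G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge University Press, 1944.
15. H. F. Weinberger, An isoperimetric inequality for the $N$-dimensional free membrane problem, *J. Rational Mech. Anal.* 5 (1956), 633–636.
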